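\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\U}{\mathcal{U}}

\title{\bf Quantitative Termination of One-counter MDPs is Undecidable,\\
Even for a Gambler with Two Bets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One-counter Markov decision processes combine choice and chance with a single
unbounded counter. Their optimal termination probabilities can be approximated
to any precision, but it was open whether they can be compared with a rational
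threshold. We prove that this is undecidable. The result holds already for
solvency games, which have no control-states, and in which a gambler repeatedly
chooses one of two bets in order to avoid ruin. Our method also gives
undecidability for energy objectives, cost bounds, and partial and conditional
expectations in finite MDPs with integer weights.
\end{abstract}

\section{Introduction}

\paragraph{The model.}
A one-counter Markov decision process (OC-MDP) is a finite MDP whose transitions
add $-1$, $0$ or $1$ to a counter. A run terminates when the counter reaches zero.
A controller who wants to avoid termination plays an energy game against chance.
One can also see him as Duplicator in the simulation game for a one-counter net,
facing a Spoiler who moves at random.
The most basic case is a \emph{solvency game}~\cite{BKSV08}.
Here the counter is the wealth of a gambler, and the same finitely many bets are
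on offer at every moment.

\paragraph{Previous results on one-counter games.}
Without chance, the winning regions have a regular shape.
Simulation between one-counter nets is semilinear and decidable~\cite{AC98,JKM00}.
Hofman, Lasota, Mayr and Totzke~\cite{HLMT13} gave a constructive proof of the
underlying Belt Theorem and showed that the problem is PSPACE-complete.
Decidability extends to energy games on one-counter graphs~\cite{AAH14}.
With chance but without choice, termination probabilities are algebraic numbers
and can be compared with a threshold, even for pushdown systems~\cite{EKM04,EY09}.

With both choice and chance, a full stack makes the comparison
undecidable~\cite{EY15}. For a single counter, almost-sure termination is
decidable in polynomial time~\cite{BBEKW10}, and the optimal termination
probability can be approximated~\cite{BBEK13}. Exact comparison was left open in
these papers, and has since been studied for restricted classes of
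strategies~\cite{AMNR25}. For solvency games, Berger, Kapur, Schulman and
Vazirani~\cite{BKSV08} showed that an optimal gambler need not settle on one bet
as he becomes rich.

The closest earlier work is by Piribauer and Baier~\cite{PB24}. They reduced the
Positivity problem for linear recurrence sequences, whose decidability is a
long-standing question, to termination of OC-MDPs and to several problems on MDPs
with integer weights. This explained why no algorithm had been found, but did not
rule one out.

\paragraph{Our contribution.}
We prove that the optimal probability of avoiding ruin in a solvency game cannot
be compared with a threshold. Two bets suffice, which is the least possible
number, and their outcomes can be taken from a fixed finite set. It is also
undecidable whether some optimal strategy is ultimately periodic.
We then settle the other problems in the following table.

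\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Comparison with a threshold & previously & this paper\\ \hline
solvency games & open & \textbf{undecidable}\\ \hline
OC-MDP termination, energy objectives & Positivity-hard \cite{PB24} & \textbf{undecidable}\\ \hline
cost bounds, integer weights & Positivity-hard \cite{PB24} & \textbf{undecidable}\\ \hline
partial and conditional expectations & Positivity-hard \cite{PB24} & \textbf{undecidable}\\ \hline
\end{tabular}
\end{center}

We borrow three ideas. Encoding a counter machine by a map that is linear on
residue classes is due to Conway~\cite{Con72}. Representing signed quantities as
differences of optimal values appears in the work of Balaji et
al.~\cite{BKNPS19} on value iteration, and in~\cite{PB24}. Summing over all
counter values with geometric weights is also from~\cite{PB24}.
The new ingredients are a simulation whose total cost is known in advance, and
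the removal of control-states.

\section{Problem Statement}

We write $x^+=\max(x,0)$, componentwise for vectors, and $[\,\cdot\,]$ for the
indicator of a condition. All probabilities in an input are rational.

\begin{definition}[Solvency Games]
A \emph{bet} is a finitely supported probability distribution on $\Z$.
A \emph{solvency game} is a finite set of bets. In each round the gambler picks a
bet, and an independent sample of it is added to his wealth. He is \emph{ruined}
if his wealth is ever at most $0$. We write $\Val(n)$ for the supremum, over all
history-dependent randomised strategies, of the probability that he is never
ruined when starting with wealth $n$.
\end{definition}

A \emph{counter strategy} maps each positive wealth to a bet. It is
\emph{ultimately periodic} if this map is. We call a strategy \emph{optimal} if it
achieves $\Val(1)$ from wealth $1$.
Fix a relation ${\bowtie}\in\{<,\le,=,\ge,>\}$.

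\medskip
\begin{tabular}{ll}
\multicolumn{2}{l}{\bf Threshold Problem for Solvency Games}\\ \hline
\sc Input: & A solvency game and a rational number $\vartheta$.\\
\sc Question: & $\Val(1)\bowtie\vartheta$ ?
\end{tabular}
\medskip

\begin{theorem}\label{thm:main}
There is a constant $K$ such that the following problems are undecidable for
solvency games with two bets and outcomes in $\{-K,\dots,1\}$:
\begin{enumerate}
\item the Threshold Problem, for each of the five relations $\bowtie$;
\item the existence of an ultimately periodic optimal counter strategy.
\end{enumerate}
\end{theorem}

\begin{remark}
By~\cite{BBEK13}, one can compute $\Val(1)$ up to any given positive error.
So the strict comparisons are in $\Sigma^0_1$ and the other three are in
$\Pi^0_1$. Our reduction shows that they are complete for these classes.
\end{remark}

We reduce from the halting problem of one fixed deterministic two-counter machine
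$\U$. By~\cite{Min67}, we can choose $\U$ so that the set of $c\in\N$ for which
$\U$ halts from counter values $(c,0)$ is $\Sigma^0_1$-complete.

\paragraph{Outline of the proof.}
The optimality equations compute maxima of linear functions, level by level.
This is enough to run a counter machine on the \emph{differences} between values.
But every maximum also contributes to the values themselves. The optimal
probability is therefore an infinite sum that depends on the whole computation.
A reduction must name a rational number that equals this sum \emph{exactly}
whenever the machine does not halt.

We arrange that the unpredictable contributions occur at isolated times
$n_0<n_1<\cdots$, and that $n_{j+1}$ can be anticipated at time $n_j$. The
contribution at time $n_j$ is then adjusted to be proportional to
$\lambda^{n_j}-\lambda^{n_{j+1}}$, so that the sum telescopes.
We carry this out for an abstract vector recurrence
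(Sections~\ref{sec:cost} and~\ref{sec:costproof}). We then serialise it into a
scalar recurrence with a single maximum, and turn the two arguments of that
maximum into two bets (Section~\ref{sec:solvency}).

\section{Networks of Predictable Cost}\label{sec:cost}

\begin{definition}[Network, Orbit, Cost]
A \emph{network} of dimension $d$ is a matrix $W\in\Q^{d\times d}$ together with a
vector $x_0\in\Q^d$. Its \emph{orbit} is given by $x_{t+1}=(Wx_t)^+$.
For a discount $\lambda\in(0,1)$ and weights $\omega_1,\dots,\omega_d>0$, the
\emph{cost} of a bounded orbit is
\[
 \cost=\sum_{t\ge0}\lambda^t\sum_{i=1}^d\omega_i\,x_t(i).
\]
A network is \emph{normal} if $W$ has zero diagonal and entries in $[-4,4]$, and
for all $t$ we have $x_t\in[0,1]^d$ and $x_t(1)=x_t(2)=x_t(3)=1$.
\end{definition}

Probabilities cannot amplify a difference between two values. So a network can
be realised only with a discount that is small compared with its dimension and
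its entries. On the other hand, the network we construct depends on the discount.
The order of quantifiers in the next theorem resolves this circularity.

\begin{theorem}[Cost Theorem]\label{thm:cost}
There are a number $d\ge4$ and an algorithm with the following behaviour.
The input is $c\in\N$, a sign $\sigma\in\{-1,1\}$, a rational
$\lambda\in(0,\frac14]$, and positive rationals $\omega_1,\dots,\omega_d$ with
$\omega_j\le\omega_4/16$ for all $j>4$. The output is a normal network of
dimension $d$ and a rational $\theta$ such that:
\begin{enumerate}
\item If $\U$ halts on $c$, then $0<\sigma\cdot(\cost-\theta)\le\omega_4$.
The sequence of supports of the vectors $x_t$ is ultimately periodic.
\item If $\U$ does not halt on $c$, then $\cost=\theta$.
There is an infinite set $E\subseteq\N$ with unbounded gaps such that, for
$t\ge1$, the number $(Wx_{t-1})(4)$ is positive if $t\in E$ and negative otherwise.
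\end{enumerate}
\end{theorem}

\section{Proof of the Cost Theorem}\label{sec:costproof}

We encode the configurations of $\U$ as \emph{points in time}. The network counts
down from one configuration to the next.

\subsection{Events}

Assign distinct primes $\pi_q>5$ to the states $q$ of $\U$, of which there are at
least two, and let $m=6\prod_q\pi_q$. A \emph{code} of the configuration
$(q,c_1,c_2)$ is any number $\pi_q2^{c_1}3^{c_2}5^l$. Its residue modulo $m$
determines $q$ and which counters are zero.

We define a multiplier $\mu_i$ for every residue $i$ modulo $m$.
Suppose that exactly one of the primes $\pi_q$ divides $i$.
If $q$ is the halting state, let $\mu_i=\infty$. Otherwise $i$ determines the next
state $q'$ and the counter changes $e_1,e_2\in\{-1,0,1\}$, and we let
\[
 \mu_i=5^a\,2^{e_1}3^{e_2}\,\pi_{q'}/\pi_q .
\]
The constant $a$ is chosen so that all these numbers are at least $2$.
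For all remaining residues, including $0$, let $\mu_i=2$.

Put $g(n)=\mu_{n\bmod m}\cdot n$. The denominator of a finite $\mu_i$ divides both
$i$ and $m$. Hence $g(n)\in\N\cup\{\infty\}$, and $\mu_im$ is an integer.
Moreover $g(n)\ge2n$, and $g$ maps a code of a non-halting configuration to a code
of its successor.

Let $n_0=\pi_{q_0}2^c$, where $q_0$ is the initial state. Let $E$ be the set of
finite numbers among $n_0,g(n_0),g(g(n_0)),\dots$. We call its elements
\emph{events}. If $\U$ halts on $c$, then $E$ is finite and its last element is
the only event $t$ with $g(t)=\infty$. Otherwise $E$ is infinite, has unbounded
gaps, and $g$ is finite on it. With the convention $\lambda^\infty=0$, in both
cases
\begin{equation}\label{eq:telescope}
 \sum_{t\in E}\bigl(\lambda^t-\lambda^{g(t)}\bigr)=\lambda^{n_0}.
\end{equation}

\subsection{Countdown and Compensation}

For $t\in\N$ define
\[
 \alpha_t=2^{-(g(t)-t)},\qquad \beta_t=\lambda^{g(t)-t},\qquad
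 \chi_t=[\,g(t)=\infty\,],
\]
where $\alpha_t=\beta_t=0$ if $g(t)=\infty$. These sequences lie in $[0,1]$ and do
not depend on $c$. If $t$ is an event, then $\alpha_t$ and $\beta_t$ describe the
distance to the next one.

Let $\nu(t)$ be the least event that is $\ge t$, or $\infty$ if there is none.
The \emph{countdown} is $y_t=2^{t-\nu(t)}$. It equals $1$ at events and lies in
$[0,\frac12]$ at all other times. Therefore
\begin{equation}\label{eq:h}
 h_t:=(2y_t-1-\alpha_t)^+=[t\in E]\,(1-\alpha_t).
\end{equation}
At an event we have $y_{t+1}=2\alpha_t$, and otherwise $y_{t+1}=2y_t$. So always
\begin{equation}\label{eq:y}
 y_{t+1}=2y_t-2h_t .
\end{equation}

Let $\kappa\in[-\frac18,\frac18]$ be a rational number, to be fixed in
Section~\ref{sec:total}, and put
\begin{equation}\label{eq:q}
 q_t=\tfrac12(1-\beta_t)-\kappa(1-\alpha_t)+\tfrac{\sigma}{8}\chi_t .
\end{equation}
For $t\ge1$ we have $\beta_t\le\frac14$, and hence $q_t\in[\frac18,\frac34]$.
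Also $q_0=0$. So $2y_t-2+q_t$ is positive at events and negative at all other
times. The \emph{compensation} is
\begin{equation}\label{eq:k}
 k_t:=(2y_t-2+q_t)^+=[t\in E]\,q_t .
\end{equation}

\subsection{The Network}

Call a sequence $u_t\in[0,1]\cap\Q$ \emph{cyclic} if $u_{t+m}=\rho u_t$ for all $t$
and some rational $\rho\in(0,1]$. Such a sequence is carried by a \emph{ring} of
$m$ coordinates that hold $u_t,\dots,u_{t+m-1}$ at time $t$. Each coordinate copies
the next one, and the last receives $\rho$ times the first. The discounted sum of a
ring coordinate is the computable rational number
\begin{equation}\label{eq:ring}
 \sum_{t\ge0}\lambda^tu_{t+l}=\frac{1}{1-\rho\lambda^m}\sum_{t<m}\lambda^tu_{t+l}.
\end{equation}

The constant sequence $1$ and the sequence $\chi_t$ are cyclic with $\rho=1$.
For each residue $i$ with $\mu_i<\infty$, the sequences $[t\equiv i]\,\alpha_t$
and $[t\equiv i]\,\beta_t$ are cyclic, with $\rho=2^{-(\mu_i-1)m}$ and
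$\rho=\lambda^{(\mu_i-1)m}$ respectively. The network has a ring for each of these
sequences. Thus $1$, $\alpha_{t+1}$, $\beta_{t+1}$ and $\chi_{t+1}$ are sums of ring
coordinates at time $t$, and $q_{t+1}$ is a linear combination of them.

There are five more coordinates $y,y',h,h',k$. Initially $y=y'=2^{-n_0}$ and
$h=h'=k=0$. They are updated by
\begin{align*}
 y&\leftarrow(2y'-2h')^+, & h&\leftarrow(4y'-4h'-1-\alpha_{t+1})^+,\\
 y'&\leftarrow(2y-2h)^+, & h'&\leftarrow(4y-4h-1-\alpha_{t+1})^+,\\
 && k&\leftarrow(4y-4h-2+q_{t+1})^+.
\end{align*}
By~\eqref{eq:h}, \eqref{eq:y}, \eqref{eq:k} and induction, they hold
$y_t,y_t,h_t,h_t,k_t$ at time $t$. The primed copies only serve to keep the
diagonal of $W$ zero.

Number the coordinates so that $1,2,3$ belong to the ring of the constant sequence
and $k$ has number $4$. The network is normal, and its dimension $d$ depends on
$\U$ alone. If $\U$ halts, then $y_t=h_t=k_t=0$ after the last event, while the
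supports of the rings have period $m$. Moreover $(Wx_{t-1})(4)=2y_t-2+q_t$, whose
sign we determined above. It remains to evaluate the cost.

\subsection{The Total Cost}\label{sec:total}

Let $\omega_y$ be the sum of the weights of $y$ and $y'$, and $\omega_h$ that of
$h$ and $h'$. Both are at most $\omega_4/8$. We now fix
\[
 \kappa=\frac1{\omega_4}\Bigl(\omega_h-\frac{2\lambda}{1-2\lambda}\,\omega_y\Bigr).
\]
Since $\lambda\le\frac14$, we have $|\kappa|\le\frac18$ as required.

Let $R$ be the contribution of the rings to the cost, which is computable
by~\eqref{eq:ring}. Equation~\eqref{eq:y} gives
$(1-2\lambda)\sum_t\lambda^ty_t=y_0-2\lambda\sum_t\lambda^th_t$. Hence
\[
 \cost=R+\frac{\omega_yy_0}{1-2\lambda}+\omega_4\sum_{t\ge0}\lambda^t(k_t+\kappa h_t).
\]
By~\eqref{eq:h}, \eqref{eq:q}, \eqref{eq:k} and~\eqref{eq:telescope}, the last sum
equals
\[
 \sum_{t\in E}\Bigl(\frac{\lambda^t-\lambda^{g(t)}}{2}+\frac\sigma8\lambda^t\chi_t\Bigr)
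 =\frac{\lambda^{n_0}}2+\frac\sigma8\sum_{t\in E}\lambda^t\chi_t .
\]
Output $\theta=R+\omega_yy_0/(1-2\lambda)+\omega_4\lambda^{n_0}/2$.
If $\U$ does not halt, then $\cost=\theta$. If it halts and $t$ is the last event,
then $\cost-\theta=\sigma\omega_4\lambda^t/8$.
This proves Theorem~\ref{thm:cost}.\qed

\section{Solvency is Undecidable}\label{sec:solvency}

A gambler has no control-state in which to keep the coordinates of a network
apart. We therefore give each coordinate its own residue class of the wealth.
The following constants depend only on $d$:
\[
 p_0=0,\quad p_i=4^{i-1}\ \ (1\le i\le d),\quad D=8p_d,\quad L=D+p_d+1,\quad M=4d^2+1 .
\]
The proofs of the next two lemmas are in Appendix~\ref{app:missing}.

\begin{lemma}[Serialisation]\label{lem:serial}
From a normal network of dimension $d\ge4$ one can compute rationals
$b_1,\dots,b_L\ge-M$ with the following properties.
\begin{enumerate}
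\item $b_1=b_L=-M$, and the positive $b_j$ sum to at most $M-1$.
\item Define $v(n)=0$ for $n<0$, $v(0)=-1$, and for $n\ge1$
\[
 v(n)=\tilde v(n)^+,\qquad\text{where}\quad \tilde v(n)=\sum_{j=1}^Lb_j\,v(n-j).
\]
Then $v(tD+p_i)=Mx_t(i)$ for $t\ge0$ and $1\le i\le d$, and $v(n)=0$ for all other
$n\ge1$. For $t\ge1$ and $1\le i\le d$ we have $\tilde v(tD+p_i)=M\,(Wx_{t-1})(i)$.
\end{enumerate}
\end{lemma}

\begin{definition}[Tail Sequence]
A \emph{tail sequence} consists of rationals $\tau_1\ge\dots\ge\tau_\ell>0$ with
$\sum_j\tau_j<1$. We put $\tau_j=0$ for $j>\ell$. Its bet has outcome $+1$ with
probability $1/(1+\tau_1)$, and outcome $-j$ with probability
$(\tau_j-\tau_{j+1})/(1+\tau_1)$ for $1\le j\le\ell$.
\end{definition}

For such bets, the increments of the value satisfy a one-sided recurrence.
With a single bet this is the classical renewal equation of ruin theory.

\begin{lemma}\label{lem:renewal}
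Consider a solvency game whose bets $a$ are given by tail sequences $\tau^a$.
Let $\Delta(n)=0$ for $n<0$, $\Delta(0)=1$, and
\begin{equation}\label{eq:renewal}
 \Delta(n)=\min_a\sum_{j\ge1}\tau^a_j\,\Delta(n-j)\qquad(n\ge1).
\end{equation}
Then $\sum_n\Delta(n)$ is finite and $\Val(1)=1/\sum_n\Delta(n)$.
A counter strategy is optimal iff at every wealth $n\ge1$ it picks a bet that
attains the minimum in~\eqref{eq:renewal}.
\end{lemma}

The coefficients in Lemma~\ref{lem:serial} have both signs, whereas tail sequences
are positive and non-increasing. We close this gap by multiplying both arguments
of the maximum by a common polynomial, and then rescaling.

\paragraph{Proof of Theorem~\ref{thm:main}.}
Take $d$ from Theorem~\ref{thm:cost} and put
\[
 C=(L+1)M,\qquad \gamma=\frac1{4C^2},\qquad \lambda=\gamma^D,\qquad \omega_i=\gamma^{p_i}.
\]
These numbers are admissible inputs for Theorem~\ref{thm:cost}. Given $c$ and
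$\sigma$, compute the network and $\theta$, and then the numbers $b_j$ of
Lemma~\ref{lem:serial}. Define the polynomials
\[
 P(z)=1-\sum_{j=1}^Lb_jz^j,\qquad Q(z)=1+z+\dots+z^L,
\]
\[
 F_A(z)=(1-2Cz)\,Q(z),\qquad F_B(z)=F_A(z)\,P(z).
\]

\begin{claim}
For $a\in\{A,B\}$ we have $F_a(\gamma z)=1-\sum_{j\ge1}\tau^a_jz^j$ for a tail
sequence $\tau^a$ of length at most $K:=2L+1$.
\end{claim}
\begin{proof}
Let $G=\sum_{j=0}^{\ell-1}G_jz^j$ be $Q$ or $QP$, where $\ell-1$ is its degree.
Then $G_0=1$, and we show that all $G_j$ lie in $[1,C]$. This is clear for $Q$.
For $QP$ and $j\ge1$, the number $G_j$ is a sum of at most $L+1$ consecutive
coefficients of $P$, among which is the coefficient of $z$ or that of $z^L$.
These two equal $M$. No coefficient of $P$ exceeds $M$, and the negative ones sum
to at least $1-M$. So $G_j\in[1,C]$.

With $G_\ell=0$ we obtain $\tau_j=\gamma^j(2CG_{j-1}-G_j)$ for $1\le j\le\ell$.
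Thus $C\gamma^j\le\tau_j\le2C^2\gamma^j$. It follows that
$\tau_{j+1}\le\gamma^j/2\le\tau_j$, and that
$\sum_j\tau_j\le2C^2\gamma/(1-\gamma)<1$.
\end{proof}

Our game consists of the two bets $A$ and $B$ given by these tail sequences.
Let $w(z)=-\sum_{n\ge0}v(n)z^n$, and define a formal power series by
\[
 \sum_{n\ge0}\Delta(n)z^n=\frac{w(\gamma z)}{F_A(\gamma z)} .
\]
Then $\Delta(0)=1$. Multiply this identity by $F_A(\gamma z)$, and separately by
$F_B(\gamma z)$. Comparing coefficients gives, for $n\ge1$,
\begin{align}
 \Delta(n)-\sum_j\tau^A_j\Delta(n-j)&=-\gamma^nv(n),\label{eq:A}\\
 \Delta(n)-\sum_j\tau^B_j\Delta(n-j)&=-\gamma^n\bigl(v(n)-\tilde v(n)\bigr).\label{eq:B}
\end{align}
Since $v(n)=\max(0,\tilde v(n))$, both right-hand sides are non-positive and at
least one is zero. So $\Delta$ satisfies~\eqref{eq:renewal}.

By Lemma~\ref{lem:serial}, $w(\gamma)=1-M\cdot\cost$. Lemma~\ref{lem:renewal} now
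yields
\[
 \Val(1)=\frac{F_A(\gamma)}{1-M\cdot\cost}.
\]
Here $F_A(\gamma)=1-\sum_j\tau_j^A>0$. We have
$\cost\le\sum_{n\ge1}\gamma^n\le2\gamma$, and so $\theta\le3\gamma<1/M$.
Let $\vartheta=F_A(\gamma)/(1-M\theta)$. If $\U$ does not halt on $c$, then
$\Val(1)=\vartheta$. If it halts, then $\Val(1)-\vartheta$ is non-zero and has sign
$\sigma$. The choice $\sigma=1$ proves Point~1 for $>$, $\le$ and $=$. The choice
$\sigma=-1$ proves it for $<$ and $\ge$.

For Point~2, note that by~\eqref{eq:A} and~\eqref{eq:B}, bet $A$ attains the
minimum at wealth $n$ iff $\tilde v(n)\le0$, and bet $B$ does iff
$\tilde v(n)\ge0$. If $\U$ halts, the strategy that picks $B$ exactly when $v(n)>0$
is optimal. It is ultimately periodic by Theorem~\ref{thm:cost}, Point~1.
If $\U$ does not halt, then for $t\ge1$ every optimal counter strategy picks $B$ at
wealth $tD+p_4$ iff $t\in E$. As $E$ is infinite and has unbounded gaps, such a
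strategy is not ultimately periodic.\qed

\section{Application to MDPs and Simulation Games}\label{sec:mdp}

\begin{definition}[Weighted MDP, OC-MDP]
A \emph{weighted MDP} is a finite directed graph whose edges carry integer
\emph{effects}, and in which every state has an outgoing edge. In a
\emph{controlled} state the strategy picks the next edge. In a \emph{random} state
it is drawn from a given distribution. The \emph{weight} of a path is the sum of
its effects.

An \emph{OC-MDP} is a weighted MDP with effects in $\{-1,0,1\}$. Its counter starts
at $1$ and is changed by the effects. A run \emph{terminates} if the counter
reaches $0$, and satisfies the \emph{energy objective} otherwise.
\end{definition}

Given an absorbing goal state, let $X$ be the weight accumulated on reaching it.
The \emph{partial expectation} of a strategy is the expectation of
$X\cdot[\text{goal is reached}]$. Its \emph{conditional expectation} is the
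expectation of $X$ given that the goal is reached. For non-negative effects, the
threshold problems for cost bounds and for conditional expectations are
decidable~\cite{HK15,BKKW17}.

A \emph{random simulation game} is played between a finite labelled Markov chain
and a one-counter net. In each round the chain makes a random step. Duplicator
must answer with an equally labelled step of the net that keeps the counter
non-negative. The \emph{value} is his optimal probability of never getting stuck.

\begin{theorem}\label{thm:mdp}
For each ${\bowtie}\in\{<,\le,=,\ge,>\}$, comparing any of the following
quantities with a given rational is undecidable:
\begin{enumerate}
\item the minimal termination probability of an OC-MDP, and the maximal
probability of the energy objective;
\item the value of a random simulation game;
\item the maximal termination probability of an OC-MDP;
\item the maximal probability, in a weighted MDP, of reaching the goal with
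$X\ge0$;
\item the maximal partial expectation and the maximal conditional expectation in a
weighted MDP.
\end{enumerate}
\end{theorem}

\begin{proof}
Points 1 and 2 follow from Theorem~\ref{thm:main}. A solvency game is an OC-MDP
with one controlled state, once its outcomes are split into unit steps.
Termination then means ruin.

For Point~2, the chain repeatedly emits a letter $\#$, then a letter that records
independent samples of both bets, and then $K$ padding letters. On $\#$,
Duplicator picks a bet. He stores its sample in his control-state, and adds it to
his counter in unit steps while reading the padding. His counter starts at $0$ and
represents the wealth minus one, so he gets stuck exactly when the gambler is
ruined. The samples of unused bets only act as extra randomisation. Hence the
value is $\Val(1)$.

Points 3--5 follow directly from the Cost Theorem; see Appendix~\ref{app:mdp}.
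\end{proof}

\section{Conclusion}

Exact analysis of one-counter systems is decidable with choice alone and with
chance alone. We have shown that it is undecidable when the two are combined, even
with no control-states and one binary choice. The periodicity that underlies
simulation checking for one-counter nets is lost against a random opponent, and
one cannot even decide whether it is present in a given game. The approximation
algorithms of~\cite{BBEK13} therefore cannot be strengthened to exact ones.

Our proof says nothing about the Positivity problem itself. The constant $K$ that
it yields is very large, and it would be interesting to know up to which bound on
the losses the problem is decidable. Finally, the games constructed here have
computable optimal strategies, by Lemma~\ref{lem:renewal}. We do not know whether
this holds for every solvency game.

\appendix

\section{Missing Proofs from Section~\ref{sec:solvency}}\label{app:missing}

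\subsection{Proof of Lemma~\ref{lem:serial}}

Let $S=\{p_0,\dots,p_d\}$. A sum of three elements of $S$ is less than $D$, and its
base-$4$ expansion determines the summands. This gives the following Sidon-type
property.
\begin{quote}
$(\ast)$\quad If two sums of three elements of $S$ are congruent modulo $D$, then
they have the same multiset of summands.
\end{quote}
In particular, the differences $p_i-p_j$ with $i\ne j$ are non-zero and pairwise
distinct modulo $D$.

Call an integer \emph{special} if it is congruent modulo $D$ to some $p_i-p_j$,
where $i=j$ is allowed. For $1\le l\le L$ define
\[
 b_l=\begin{cases}
 -Mx_0(i) & \text{if } l=p_i,\ 1\le i\le d \quad\text{(start delays)},\\
 W_{ij} & \text{if } l=D+p_i-p_j,\ 1\le i,j\le d,\ i\ne j\quad\text{(working delays)},\\
 0 & \text{for all other special } l,\\
 -M & \text{if $l$ is not special.}
 \end{cases}
\]
This is well defined by $(\ast)$, and all $b_l$ are at least $-M$.
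Normality gives $b_1=b_4=-M$. The number $L$ is not special, so $b_L=-M$.
Only working delays can have positive coefficients, and these sum to at most
$4d^2=M-1$. This proves Point~1.

We prove Point~2 by induction on $n\ge1$. Call the numbers $tD+p_i$ with $t\ge0$
and $0\le i\le d$ \emph{slots}. By induction, only earlier slots contribute to
$\tilde v(n)$, and $v(n')\in[0,M]$ for $1\le n'<n$.

\paragraph{Case 1: $n=tD+p_i$ is a slot.}
The delay from an earlier slot $t'D+p_j$ is special. By $(\ast)$, it is a start
delay iff $i\ge1$, $j=0$ and $t'=t$. It is a working delay iff $i,j\ge1$, $i\ne j$
and $t'=t-1$. All other special delays contribute nothing. There are three
possibilities.
\begin{itemize}
\item If $i=0$, then $\tilde v(n)=0$.
\item If $i\ge1$ and $t=0$, then $\tilde v(n)=-Mx_0(i)\,v(0)=Mx_0(i)$.
\item If $i\ge1$ and $t\ge1$, then the start delay reads $v(tD)=0$. Since $W$ has
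zero diagonal, $\tilde v(n)=\sum_jW_{ij}\,Mx_{t-1}(j)$.
\end{itemize}
In each case $v(n)$ is as claimed.

\paragraph{Case 2: $n=tD+u$ with $0\le u<D$ and $u\notin S$.}
We first find $k\in\{1,2,3\}$ with $p_k<u$ and $b_{u-p_k}=-M$.

Suppose that $u<16$. The special numbers in $\{1,\dots,14\}$ are $1,3,4,12$, and
$b_1=b_4=-M$. Since $u\notin\{0,1,4\}$, we can take $k=1$ unless $u=13$.
For $u=13$ we take $k=2$, with delay $9$.

Now let $u>16$, and suppose that $u-p_1$, $u-p_2$ and $u-p_3$ are all special.
Fix $i,j$ with $u\equiv p_1+p_i-p_j \pmod D$. For $k\in\{2,3\}$ there are $i',j'$
with $u\equiv p_k+p_{i'}-p_{j'}$, and then
\[
 p_1+p_i+p_{j'}\equiv p_k+p_{i'}+p_j \pmod D .
\]
By $(\ast)$ we have $k=i$ or $k=j'$. The latter gives $u\equiv p_{i'}$, which
contradicts $u\notin S$. So $i=k$ for both $k=2$ and $k=3$, which is impossible.
Hence one of the three delays is not special, and its coefficient is $-M$.

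By normality and induction, $v(tD+p_k)=M$. So this slot contributes $-M^2$ to
$\tilde v(n)$. The term $v(0)=-1$ contributes at most $M$. All other terms together
contribute at most $(M-1)M$, by Point~1. Therefore $\tilde v(n)\le0$ and
$v(n)=0$.\qed

\subsection{Proof of Lemma~\ref{lem:renewal}}

All $\Delta(n)$ are non-negative. For any bet $a$ and any $N$,
\[
 \sum_{n\le N}\Delta(n)\le1+\Bigl(\sum_j\tau_j^a\Bigr)\sum_{n\le N}\Delta(n).
\]
Since $\sum_j\tau^a_j<1$, the sum $s_\infty=\sum_n\Delta(n)$ is finite.

Let $s(n)=\sum_{l<n}\Delta(l)$. Then $s(n)=0$ for $n\le0$, $s(1)=1$, and $s(n)$
tends to $s_\infty$. Let $\xi$ be a sample of a bet with tail sequence $\tau$.
For $n\ge1$,
\begin{align*}
 (1+\tau_1)\bigl(\mathbb{E}\,s(n+\xi)-s(n)\bigr)
 &=\Delta(n)-\sum_{j\ge1}(\tau_j-\tau_{j+1})\sum_{l=1}^j\Delta(n-l)\\
 &=\Delta(n)-\sum_{l\ge1}\tau_l\,\Delta(n-l).
\end{align*}
This is at most $0$, with equality iff the bet attains the minimum
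in~\eqref{eq:renewal}. So under every strategy, $s$ applied to the wealth and
stopped at ruin is a bounded supermartingale. It is a martingale if the strategy
always attains the minimum.

Each bet has positive mean $(1-\sum_j\tau_j)/(1+\tau_1)$, and the outcomes are
bounded. By Azuma's inequality, under every strategy the wealth almost surely
tends to infinity unless ruin occurs. The supermartingale therefore converges to
$s_\infty\cdot[\text{no ruin}]$. So the probability of avoiding ruin from wealth
$1$ is at most $1/s_\infty$, with equality for strategies that always attain the
minimum.

Finally, under any counter strategy each wealth $n\ge1$ is reached with positive
probability, by $n-1$ consecutive wins. If the strategy misses the minimum at $n$,
then the expectation of the supermartingale strictly drops, and the strategy is
not optimal.\qed

\section{MDPs with Control-states}\label{app:mdp}

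We prove Points 3--5 of Theorem~\ref{thm:mdp} with one construction. It uses a
payoff function $\varphi$ on $\Z$ and a triple $(f_0,f_1,f_2)$, which are either
\[
 \varphi(n)=\pm[n\ge0]\ \text{ with }\ \pm(1,-1,0),
 \qquad\text{or}\qquad
 \varphi(n)=(n+1)^+\ \text{ with }\ (1,-2,1).
\]
In each case $\varphi$ vanishes on negative numbers, $\sum_lf_l=0$, and
$\sum_lf_l\,\varphi(n-l)=[n=0]$.

\paragraph{The MDP.}
Let $\eta=1/(2d+33)$ and $\varepsilon=\eta/4$. Apply Theorem~\ref{thm:cost} with
$\lambda=\varepsilon/2$, $\omega_4=16$ and all other weights equal to $1$.
Put $W_{0j}=0$ and $x_0(0)=0$. There are random states
$\mathit{init},s_0,\dots,s_d$, controlled states $o_1,\dots,o_d$, and a final state
$\mathit{stop}$. The edges are as follows.
\begin{itemize}
\item From $\mathit{init}$, loop with effect $+1$ or move to $s_0$ with effect $0$,
each with probability $\frac12$.
\item From $o_i$, the controller moves to $s_i$ or to $s_0$, with effect $0$.
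\item From $s_i$, move to $o_j$ with effect $-1$ and probability
$\eta\omega_j+\varepsilon W_{ij}$, for $1\le j\le d$.
Move to $\mathit{stop}$ with effect $-l$ and probability
$\eta+\varepsilon f_lx_0(i)$, for $l=0,1,2$.
With the remaining probability, move to $s_0$ with effect $-1$.
\end{itemize}
The listed probabilities for $s_i$ are non-negative and sum to at most
$2\eta(d+15)+3\eta=1$. Each $s_i$ moves to $\mathit{stop}$ with total probability
$3\eta$. So $\mathit{stop}$ is reached almost surely under every strategy.

\begin{lemma}\label{lem:affine}
Start in $\mathit{init}$ with weight $0$. The maximal expectation of $\varphi$,
applied to the weight on reaching $\mathit{stop}$, is attained and equals
\[
 \frac{\eta}{1+3\eta}\Bigl(\frac\varepsilon2\cdot\cost+\frac74\sum_{n\ge0}2^{-n}\varphi(n)\Bigr).
\]
\end{lemma}
\begin{proof}
Let $V(s,n)$ be the optimal expectation from state $s$ with current weight $n$.
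After leaving $\mathit{init}$ the weight never increases. So for
$s\ne\mathit{init}$ we have $V(s,n)=0$ when $n<0$, and the other values and
optimal choices are determined by induction on $n$. Write $Z(n)=V(s_0,n)$ and
\[
 Y_j(n)=V(o_j,n)-Z(n)=\bigl(V(s_j,n)-Z(n)\bigr)^+ .
\]
For $n\ge0$ and $0\le i\le d$,
\begin{align*}
 V(s_i,n)={}&(1-3\eta)Z(n-1)+\sum_{j=1}^d(\eta\omega_j+\varepsilon W_{ij})\,Y_j(n-1)\\
 &+\eta\sum_{l=0}^2\varphi(n-l)+\varepsilon x_0(i)\,[n=0].
\end{align*}
Subtracting the equation for $i=0$ gives $Y_i(n)=\varepsilon^{n+1}x_n(i)$ for all
$n\ge0$, by induction. Now multiply the equation for $i=0$ by $2^{-n}$ and sum over
$n\ge0$. The series converge because $|Z(n)|\le n+1$, and we get
\[
 \frac{1+3\eta}{2}\sum_{n\ge0}2^{-n}Z(n)
 =\frac{\eta\varepsilon}{2}\cdot\cost+\frac{7\eta}{4}\sum_{n\ge0}2^{-n}\varphi(n).
\]
The claim follows since $V(\mathit{init},0)=\sum_{n\ge0}2^{-n-1}Z(n)$.
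\end{proof}

The series in Lemma~\ref{lem:affine} equals $\pm2$ or $4$. The optimal expectation
is thus a strictly increasing affine function of the cost, with computable rational
coefficients. By Theorem~\ref{thm:cost}, all five comparisons with a threshold are
undecidable for it.

\paragraph{The objectives.}
For Point~3, take $\varphi(n)=-[n\ge0]$. Split the effect $-2$ into two unit steps
and give $\mathit{stop}$ a loop with effect $0$. The counter is the weight plus
one, so a run terminates iff its final weight is negative. The termination
probability is therefore $1$ plus the expectation of $\varphi$.

For Point~4, take $\varphi(n)=[n\ge0]$ and let $\mathit{stop}$ be the goal.

For Point~5, take $\varphi(n)=(n+1)^+$ and add an initial edge with effect $+1$.
In $\mathit{stop}$, let the controller choose between the goal and a second
absorbing state. His best choice yields the positive part of the total weight.
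So the maximal partial expectation is the quantity in Lemma~\ref{lem:affine}.

To pass to conditional expectations, scale all effects so that the threshold
$\vartheta$ becomes an integer. Then add an initial fair coin that either starts
the MDP or moves to the goal with effect $-\vartheta$. A strategy with partial
expectation $e$ now has partial expectation $(e-\vartheta)/2$, and it reaches the
goal with a probability in $[\frac12,1]$. The maximal $e$ is attained. Hence the
maximal conditional expectation is negative, zero or positive according as the
maximal $e$ is below, equal to or above $\vartheta$.\qed

\end{document}
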